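\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\VV}{\mathbb V}
\newcommand{\bG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\0}{{\bar 0}}
\newcommand{\1}{{\bar 1}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Xb}{X^{\square}}
\newcommand{\mull}{\mathsf m}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\spc}{\mathrm{sp}}
\DeclareMathOperator{\Hom}{Hom}
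\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rad}{rad}

\newcounter{introsections}
\newcommand{\introsection}{\stepcounter{introsections}\medskip\noindent 1.\arabic{introsections}.\ }

\title[Modular Schur duality of classical type]{Modular Schur duality of classical type and characters of ortho-symplectic supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the irreducible characters of the ortho-symplectic supergroup $SpO(2n|m)$, and of its Frobenius kernel, in characteristic $p>(4n+2m+1)^2$. Every decomposition number of a baby Verma module is an explicit alternating sum of $p$-Kazhdan--Lusztig polynomials attached to an affine flag variety of classical type.

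The main step is a Schur duality which holds in all tensor degrees when $p>8mn+2$: a homomorphism between tensor powers of the natural module which factors through a module induced from the even subgroup is a linear combination of Brauer diagrams.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\introsection
Bao, Kujawa, Li and Wang \cite{BKLW} used flag varieties of types $B$ and $C$ to realize the Schur duality between a coideal algebra and a Hecke algebra of type $B$, together with its canonical bases. The motivation came from \cite{BW}, where these bases solve the irreducible character problem in category $\mathcal O$ for the complex ortho-symplectic Lie superalgebras. (See also \cite{Bao}, and \cite{GS} for finite-dimensional modules.)

In characteristic $p$, the tilting characters of a reductive group are given by parity sheaves on affine flag varieties, by the theorem of Riche and Williamson \cite{RW}. Sobaje \cite{So} showed that they determine the irreducible characters. For the supergroup $GL(m|n)$, polynomial representations provide a link with the symmetric groups \cite{BK}. For the ortho-symplectic supergroups, Shu and Wang \cite{SW} classified the simple modules, and Wang and Zhao \cite{WZ} studied the modules of the Lie superalgebra. To our knowledge no general character formula is known. So we ask:

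\smallskip
(Q1). Do flag varieties of classical type govern the irreducible characters of the ortho-symplectic supergroups in characteristic $p$?
\smallskip

Over $\mathbb C$, the Brauer algebra connects these supergroups with the classical groups. It maps onto the endomorphism algebra of a tensor space \cite{LZ}, and this allows one to compute characters by lifting idempotents \cite{CW,CH,ES}. In characteristic $p$ such surjectivity cannot be taken for granted. Coulembier, Etingof, Kleshchev and Ostrik \cite{CEKO} showed that its analogue for $GL(m|n)$ is false. This leads to a second question:

\smallskip
(Q2). How much of the Schur duality of classical type survives for supergroups in characteristic $p$?

\introsection
In this paper we answer (Q1) for all ranks, under a quadratic lower bound on $p$, by way of an answer to (Q2). Let $G$ be the identity component of $SpO(2n|m)$, and let $M=2n+m$.

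Call a homomorphism \emph{relatively projective} if it factors through a module induced from the even subgroup. We prove that for $p>8mn+2$ every relatively projective homomorphism between tensor powers of the natural module of $SpO(2n|m)$ is a combination of Brauer diagrams (Theorem~\ref{thm:duality}). There is no restriction on the tensor degrees.

For $p>(2M+1)^2$ we deduce the following formula (Theorem~\ref{thm:main}):
\begin{equation}\label{eq:intro}
[\hat Z(\mu):\hat L(\La^\flat)]=\sum_I\sgn_\mu(I)\,d_{\mu^I,\kappa(\La)}.
\end{equation}
Here $\hat Z$ and $\hat L$ denote the baby Verma modules and the simple modules of $G_1T$. The weight $\La$ runs over a fundamental domain for translation by $p$ times the weight lattice, and so does $\La^\flat$. The partitions $\mu^I$ and $\kappa(\La)$ and the signs are explicit, and $\La^\flat$ is the smallest $\mu$ for which the sum is nonzero. Each $d_{\nu,\kappa}$ is either zero or the value at $1$ of a $p$-Kazhdan--Lusztig polynomial for the affine flag variety of an odd orthogonal group. All irreducible characters of $G_1T$ and of $G$ follow (Corollary~\ref{cor:irr}).

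\introsection
Here is an outline of the argument.

In Section~\ref{sec:tensor} we compute the character of the summand of tensor space cut out by an idempotent of the Brauer algebra. This is a $p$-adic form of the lifting method of \cite{CW,CH}. For the symplectic group, the relation between the Brauer algebra and tilting modules is due to Donkin and Tange \cite{DT}.

Section~\ref{sec:duality} contains the main new idea. The invariants of the even subgroup are built from the bilinear form and the parity operator. After tensoring with the algebra $E$ of functions on the odd quotient of the supergroup by its even subgroup, the parity operator becomes a homomorphism of supergroup modules. The module $E$ is a summand of a tensor power of degree $4mn$. Hence only three homomorphisms of small degree need to be written in terms of diagrams, and for these the theorem over $\mathbb C$ suffices.

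In Section~\ref{sec:summands} we attach to $\La$ an explicit primitive idempotent. The duality shows that its image is indecomposable. In Section~\ref{sec:frob} we restrict this image to the Frobenius kernel, adapting the standard passage from tilting modules to projective modules for reductive groups \cite[II.11, II.E]{Ja}. In Section~\ref{sec:formula} a determinant identity turns the result into \eqref{eq:intro}.

\introsection
Two questions are left open. We do not treat small $p$. Also, the rank of the flag variety in \eqref{eq:intro} grows linearly with $p$, and we do not prove that the $p$-Kazhdan--Lusztig polynomials can be replaced by ordinary ones when $p$ is very large. Such a statement would be the analogue of Lusztig's character formula. The affine version \cite{FLLLW} of \cite{BKLW}, and the relation between Brauer categories and coideal algebras studied in \cite{BSW}, seem to be the right setting for it.

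\medskip
Notations: $\kk$ is an algebraically closed field of characteristic $p>3$. We fix $n,m\ge1$ and put $r=\lfloor m/2\rfloor$ and $M=2n+m$. All modules are finite-dimensional. We write $R\mid R'$ if $R$ is isomorphic to a direct summand of $R'$. The transpose of a partition $\nu$ is $\nu'$.

\section{Tensor spaces and affine flag varieties}\label{sec:tensor}

In this section we set up the action of the Brauer algebra on tensor space. We then express the character of the image of an idempotent through $p$-Kazhdan--Lusztig polynomials.

\subsection{The supergroup}

Let $V=V_\0\oplus V_\1$ have dimension $(2n|m)$. It carries a non-degenerate even form $(\cdot,\cdot)$, skew-symmetric on $V_\0$ and symmetric on $V_\1$. Let $\bG=SpO(2n|m)$ be its isometry supergroup, with Lie superalgebra $\g\cong\mathfrak{osp}(m|2n)$ and even subgroup $\bG_0=Sp(V_\0)\times O(V_\1)$. The identity components are $G$ and $G_0$. All of these have split forms over $\Z_p$.

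Let $\Pi\in\bG_0$ be the parity operator of $V$. A \emph{$\bG$-module} is a rational $\bG_0$-module with a compatible action of $U(\g)$, graded by the eigenspaces of $\Pi$. Up to parity shifts these are all the representations of $\bG$; see \cite{Ma}. A \emph{$G$-module} is a rational $G_0$-module with a compatible action of $U(\g)$. Its parity can be recovered from $-\Pi\in G_0$ and will play no role. For a module $R$ over the even subgroup we write $\Ind R=U(\g)\otimes_{U(\g_\0)}R$.

\subsection{Weights}

Let $T\subset G_0$ be a maximal torus, $W$ the Weyl group of $G_0$, and $X=\bigoplus_{i=1}^{n+r}\Z\ep_i$ the character group of $T$. The weights of $V_\0$ are $\pm\ep_i$ for $i\le n$. Those of $V_\1$ are $\pm\ep_j$ for $j>n$, together with $0$ if $m$ is odd. For $\mu=\sum\mu_i\ep_i$ put $|\mu|=\sum\mu_i$ and $\|\mu\|=\max|\mu_i|$.

We order $X$ totally, first by $|\mu|$ and then lexicographically. Let $\Phi_\0^+$ and $\Phi_\1^+$ be the sets of positive even and odd roots for this order. Let $\rho_\0,\rho_\1$ be their half sums, and $\rho=\rho_\0-\rho_\1$. Then
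\[
2\rho_\1=m(\ep_1+\dots+\ep_n),\qquad \rho_i=n+1-i-\tfrac m2\ \ (i\le n),\qquad\rho_{n+j}=\tfrac m2-j .
\]

The \emph{top weight} of a module $R$ is its largest weight. If it has multiplicity one, let $R^\tp$ denote the indecomposable summand of $R$ containing it. By the Krull--Schmidt theorem this \emph{top summand} is well defined up to isomorphism. It is shared by every summand of $R$ which contains the top weight. It follows that $(R\otimes R')^\tp\cong(R^\tp\otimes R')^\tp$ when both top weights have multiplicity one.

\subsection{The Brauer algebra}

Consider the universal linear symmetric monoidal category generated by an object of dimension $t$ with a skew-symmetric self-duality. Its morphism spaces have bases of Brauer diagrams. Let $B_d(t)$ be the endomorphism algebra of the $d$th tensor power of the generator. This is the classical Brauer algebra with parameter $-t$, and we embed the symmetric group $\Sy_d$ in it through the symmetry of the category. A map $V^{\otimes a}\to V^{\otimes b}$ is called \emph{diagrammatic} if it is a linear combination of the maps defined by Brauer diagrams.

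Let $B_d=B_d(2n-m)$ over $\kk$. It acts on $V^{\otimes d}$. Choose $N$ with
\begin{equation}\label{eq:N}
N\ge d,\qquad 2N\equiv2n-m\pmod p,
\end{equation}
and let $\VV=\kk^{2N}$ be the natural module of $Sp_{2N}$. By \cite{DDH},
\begin{equation}\label{eq:DDH}
B_d\cong\End_{Sp_{2N}}(\VV^{\otimes d}).
\end{equation}
Let $\Delta_N(\nu)$ and $T_N(\nu)$ be the Weyl module and the indecomposable tilting module of $Sp_{2N}$ with highest weight $\nu$. The module $\VV^{\otimes d}$ is tilting.

Let $S^\nu$ be the Specht modules and $D^\kappa$, for $p$-regular $\kappa$, the simple modules of $\Sy_d$ \cite{J1}. Recall that $[S^\kappa:D^\kappa]=1$, and that $[S^\nu:D^\kappa]=0$ unless $\kappa$ dominates $\nu$. The diagrams with a cap span an ideal of $B_d$ with quotient $\kk\Sy_d$, so $D^\kappa$ is a simple $B_d$-module. Choose a primitive idempotent $e_\kappa\in B_d$ with $e_\kappa D^\kappa\ne0$, and put
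\[
V(\kappa)=e_\kappa V^{\otimes d}.
\]

Let $V^+\subset V$ be the sum of the weight spaces of $\ep_1,\dots,\ep_{n+r}$. The weights of $V^{\otimes d}$ satisfy $|\mu|\le d$, and those with $|\mu|=d$ make up $(V^+)^{\otimes d}$. As $V^+$ is isotropic, $B_d$ acts there through $\kk\Sy_d$. Lift the image of $e_\kappa$ to an idempotent of $\Z_p\Sy_d$ and apply \cite{BR}. This gives
\begin{equation}\label{eq:hook}
\ch e_\kappa(V^+)^{\otimes d}=\sum_{\nu\vdash d}[S^\nu:D^\kappa]\,\mathrm{hs}_\nu ,
\end{equation}
where $\mathrm{hs}_\nu$ is the hook Schur polynomial. It vanishes unless $\nu_{n+1}\le r$. In that case its top term is $e^{\nu^\natural}$, where
\[
\nu^\natural=(\nu_1,\dots,\nu_n,\bar\nu'_1,\dots,\bar\nu'_r),\qquad\bar\nu=(\nu_{n+1},\nu_{n+2},\dots).
\]
The same computation for $\VV$, together with \eqref{eq:DDH}, shows that $e_\kappa\VV^{\otimes d}\cong T_N(\kappa)$.

\subsection{Characters}

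We put
\[
d_{\nu,\kappa}=(T_N(\kappa):\Delta_N(\nu)),
\]
which is zero for $|\nu|>|\kappa|$. We recall the description of these numbers in \cite[Theorem~8.9]{RW}, valid for every $p$. Let the affine Weyl group act by the $p$-dilated dot action. Then $d_{\nu,\kappa}=0$ unless $\nu=y\bullet\la$ and $\kappa=w\bullet\la$ for one weight $\la$ in the closed fundamental alcove. Take $y,w$ minimal in their cosets for the finite Weyl group on the left, and maximal in their cosets for the stabilizer of $\la$ on the right. Then
\begin{equation}\label{eq:RW}
d_{\nu,\kappa}={}^pn_{y,w}(1),
\end{equation}
where ${}^pn_{y,w}$ is the antispherical $p$-Kazhdan--Lusztig polynomial. It is defined by the stalks of parity sheaves on the affine flag variety of $SO_{2N+1}$.

Let $h_j$ be the complete symmetric functions. The universal symplectic character is
\begin{equation}\label{eq:sp}
\mathbf{sp}_\nu=\tfrac12\det\big(h_{\nu_a-a+b}+h_{\nu_a-a-b+2}\big)_{1\le a,b\le k},
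\end{equation}
for any $k\geq 1$ with $\nu_{k+1}=0$. It equals the Schur function $s_\nu$ plus terms of lower degree, and it specializes to $\ch\Delta_N(\nu)$ if $\nu_{N+1}=0$; see \cite{KT}. Let $\spc_\nu\in\Z[X]$ be its image under the specialization
\begin{equation}\label{eq:H}
\sum_jh_jz^j\longmapsto H(z)=\prod_{\gamma\text{ weight of }V_\1}(1+e^\gamma z)\prod_{\gamma\text{ weight of }V_\0}(1-e^\gamma z)^{-1}.
\end{equation}

\begin{prop}\label{prop:char}
Let $e\in B_d$ be an idempotent. The multiplicities $(e\VV^{\otimes d}:\Delta_N(\nu))$ are the same for all $N$ satisfying \eqref{eq:N}, and
\[
\ch eV^{\otimes d}=\sum_\nu(e\VV^{\otimes d}:\Delta_N(\nu))\,\spc_\nu .
\]
In particular, $\ch V(\kappa)=\sum_\nu d_{\nu,\kappa}\,\spc_\nu$.
\end{prop}

\begin{proof}
The Brauer algebra is split over $\mathbb F_p$ \cite{GL}, so after conjugation $e$ is defined over $\mathbb F_p$. Let $\mathcal R$ be the $p$-adic completion of $\Z_p[s]$, and let $t=2n-m+ps$. Lift $e$ to an idempotent $\tilde e$ of $B_d(t)$ over $\mathcal R$. At $s=0$ it acts on $V_{\Z_p}^{\otimes d}$, and at $s=(2N-2n+m)/p$ it acts on $\VV_{\Z_p}^{\otimes d}$. Its images have the same characters as those of $e$.

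Let $g$ be an even isometry of one of these spaces, and let $b$ be a diagram. The supertrace of $b\circ g^{\otimes d}$ is a product of factors $\pm\str(g^j)$, one for each loop in the closure of $b$. The signs and the exponents $j\ge0$ depend only on $b$, the exponents have sum at most $d$, and $\str(g^0)=t$. Hence there is a single symmetric function
\[
\sum_{|\nu|\le d}a_\nu(s)\,\mathbf{sp}_\nu,\qquad a_\nu\in\mathcal R[1/p],
\]
which gives $\str(\tilde e\circ g^{\otimes d})$ when the $j$th power sum is specialized to $\str(g^j)$.

At $s=(2N-2n+m)/p$ we get $a_\nu(s)=(e\VV^{\otimes d}:\Delta_N(\nu))$. This is an integer between $0$ and $\dim B_d$, because $\sum_\nu(\VV^{\otimes d}:\Delta_N(\nu))^2=\dim B_d$. So $a_\nu$ takes some value infinitely often on $\Z_p$. By Strassman's theorem it is constant. Finally take $s=0$ and $g\in\Pi T$. The supertrace becomes the ordinary character, and the specialization becomes \eqref{eq:H}.
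\end{proof}

\section{A Schur duality in characteristic $p$}\label{sec:duality}

In this section we assume that $p>8mn+2$. We show that relatively projective homomorphisms between tensor spaces are diagrammatic, first in small degrees and then in all degrees.

\subsection{The algebra $E$}

Let $E=\Hom_{U(\g_\0)}(U(\g),\kk)$. This is a supercommutative algebra in the category of $\bG$-modules. Let $J$ be the kernel of the evaluation $\ev:E\to\kk$ at $1$. By the PBW theorem, the graded algebra of $E$ for the $J$-adic filtration is the exterior algebra $\bigwedge\g_\1^*$, on which $\g_\1$ acts by contractions. Since $\g_\1\cong V_\0\otimes V_\1$, the line $J^{2mn}$ is a trivial $\bG_0$-module. It generates the module $E$, so $E\cong\Ind\kk$ by a dimension count (cf.\ \cite{BF}). Let $\int:E\cong\Ind\kk\to\kk$ be the natural map. These constructions also work over $\Z_p$.

For a $\bG$-module $R$, the tensor identities show that $E\otimes R$ is both induced and coinduced from $R|_{\bG_0}$. In particular, $\ev\otimes1$ is a bijection $(E\otimes R)^{\bG}\to R^{\bG_0}$. We define
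\[
\Tr=({\textstyle\int}\otimes1)\circ(\ev\otimes1)^{-1}:R^{\bG_0}\longrightarrow R^{\bG}.
\]

A homomorphism of $\bG$-modules is \emph{relatively projective} if it factors through some $\Ind R'$. A module is relatively projective if its identity map is. By adjunction, any map $\Ind R'\to R$ factors through $\int\otimes1:E\otimes R\to R$. This has two consequences. First, the relatively projective maps form a tensor ideal. Second, the relatively projective maps $\kk\to R$ are exactly the elements of the image of $\Tr$.

Let $c\in V\otimes V$ be the invariant tensor dual to the form. A \emph{matching} is a vector $\sigma c^{\otimes j}\in V^{\otimes2j}$ with $\sigma\in\Sy_{2j}$. Write $\Pi_i$ for $\Pi$ acting in the $i$th tensor factor. The components of $c$ in $V_\0^{\otimes2}$ and $V_\1^{\otimes2}$ are $(c\pm\Pi_1c)/2$. So the first fundamental theorem for $Sp_{2n}$ and $O_m$ \cite{DP} says that $(V^{\otimes b})^{\bG_0}$ is spanned by the vectors
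\begin{equation}\label{eq:coloured}
\Big(\prod_{i\in K}\Pi_i\Big)v,\qquad v\text{ a matching},\quad K\subseteq\{1,\dots,b\}.
\end{equation}

\begin{lem}\label{lem:E}
There are homomorphisms $\iota:E\to V^{\otimes4mn}$ and $\pi:V^{\otimes4mn}\to E$ of $\bG$-modules with $\pi\iota=1$.
\end{lem}

\begin{proof}
The functional $\ell(v\otimes v')=(\Pi v,v')$ is $\bG_0$-invariant. So there is a $\bG$-map $\hat\ell:V^{\otimes2}\to E$ with $\ev\circ\hat\ell=\ell$. Let $v\in V_\0$ and $v'\in V_\1$. Then $\hat\ell(v\otimes v')$ lies in $J$. Up to sign, its class in $J/J^2=\g_\1^*$ is
\[
x\longmapsto\ell(x(v\otimes v'))=-(xv,v')+(v,xv')=-2(xv,v').
\]
Thus $\hat\ell$ induces an isomorphism $V_\0\otimes V_\1\to J/J^2$.

Let $\pi$ be $\hat\ell^{\otimes2mn}$ followed by multiplication in $E$. The alternating tensors in $(V_\0\otimes V_\1)^{\otimes2mn}$ form a trivial $\bG_0$-submodule of $V^{\otimes4mn}$. Since $(2mn)!\ne0$ in $\kk$, the map $\pi$ sends this line onto $J^{2mn}$. The inverse map from $J^{2mn}$ extends to a $\bG$-map $\iota$ on $E\cong\Ind\kk$, and $\pi\iota=1$.
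\end{proof}

\subsection{Small degrees}

We use the theorem of Lehrer and Zhang \cite{LZ}: in characteristic zero, the $\bG$-invariants of $V^{\otimes b}$ are spanned by the matchings.

\begin{lem}\label{lem:small}
If $a+b<p$, every relatively projective map $V^{\otimes a}\to V^{\otimes b}$ is diagrammatic.
\end{lem}

\begin{proof}
By the self-duality of $V$ we may assume that $a=0$, and then that $b=2j$. We must show that $\Tr$ sends each vector \eqref{eq:coloured} into the span of the matchings. The image is the reduction of a $\bG$-invariant vector of $V_{\Z_p}^{\otimes b}$. By \cite{LZ}, that vector lies in the $\Q_p$-span of the matchings. So it is enough to prove that their $\Z_p$-span is saturated in $V_{\Z_p}^{\otimes b}$. Equivalently, we show that $\dim F\Sy_b\,c^{\otimes j}$ is the same for $F=\Q_p$ and $F=\mathbb F_p$.

Let $\bigwedge^2V$ be the super exterior square. Let $\eta\in\Z_p\Sy_b$ be the idempotent which projects $V^{\otimes b}$ onto the super symmetric power $\Sym^j(\bigwedge^2V)$. We have $\mathfrak{gl}(V)c=\bigwedge^2V$, because the form is non-degenerate. For $x\in\mathfrak{gl}(V)$ and $f\in\Sym^i(\bigwedge^2V)$ with $i<j$,
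\[
x(c^{j-i}f)=(j-i)\,c^{j-i-1}(xc)f+c^{j-i}(xf).
\]
By induction on $i$, the vector $c^{\otimes j}$ generates $\eta V_F^{\otimes b}$ as a $\mathfrak{gl}(V_F)$-module. The actions of $\Sy_b$ and $\mathfrak{gl}(V_F)$ commute. Therefore $u\in F\Sy_b$ kills $c^{\otimes j}$ if and only if $u\eta$ kills $V_F^{\otimes b}$. So the dimension in question is $\dim A_F\eta$, where $A_F$ is the image of $F\Sy_b$ in $\End(V_F^{\otimes b})$.

Since $b<p$, the ring $\Z_p\Sy_b$ is a product of matrix rings over $\Z_p$. The identity of each factor acts by an idempotent, which vanishes modulo $p$ only if it vanishes. Hence $A_F$ consists of the same factors for both fields. The rank of $\eta$ in each factor is also the same for both fields.
\end{proof}

\subsection{All degrees}

\begin{thm}\label{thm:duality}
Let $p>8mn+2$. For all $a,b\ge0$, every relatively projective homomorphism $V^{\otimes a}\to V^{\otimes b}$ of $\bG$-modules is diagrammatic.
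\end{thm}

\begin{proof}
Again it suffices to treat the image under $\Tr$ of a vector \eqref{eq:coloured}. The operator $\Pi$ is an endomorphism of $V|_{\bG_0}$. By coinduction it gives an endomorphism $\hat\Pi$ of the $\bG$-module $E\otimes V$ with
\[
(\ev\otimes1)\circ\hat\Pi=\Pi\circ(\ev\otimes1).
\]
Let $\hat\Pi_i$ be $\hat\Pi$ acting on $E$ and the $i$th factor $V$ of $E\otimes V^{\otimes b}$. The vector $(\prod_{i\in K}\hat\Pi_i)(1_E\otimes v)$ is $\bG$-invariant, and $\ev\otimes1$ sends it to \eqref{eq:coloured}. Hence
\[
\Tr\Big(\Big(\prod_{i\in K}\Pi_i\Big)v\Big)=({\textstyle\int}\otimes1)\Big(\prod_{i\in K}\hat\Pi_i\Big)(1_E\otimes v).
\]
Insert $\pi\iota=1$ between all consecutive maps on the right. The result is obtained, by composition and tensor product, from $v$, permutations of tensor factors, and the three maps
\begin{gather*}
\iota(1_E):\kk\to V^{\otimes4mn},\qquad{\textstyle\int}\circ\pi:V^{\otimes4mn}\to\kk,\\
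(\iota\otimes1)\hat\Pi(\pi\otimes1):V^{\otimes(4mn+1)}\to V^{\otimes(4mn+1)}.
\end{gather*}
These factor through $E$ or $E\otimes V$, and their total degrees are at most $8mn+2<p$. By Lemma~\ref{lem:small} they are diagrammatic.
\end{proof}

\begin{cor}\label{cor:indec}
Let $e\in B_d$ be a primitive idempotent. If the $\bG$-module $eV^{\otimes d}$ has a nonzero relatively projective summand, then it is indecomposable.
\end{cor}

\begin{proof}
We may take the summand to be indecomposable. By Theorem~\ref{thm:duality}, the projection onto it is the action of an element of the local algebra $eB_de$. This element is not nilpotent, so it is invertible. Hence the projection is the identity of $eV^{\otimes d}$.
\end{proof}

\begin{rem}
By Lemma~\ref{lem:E} and Corollary~\ref{cor:indec}, every indecomposable summand of $E\otimes V^{\otimes a}$ is of the form $eV^{\otimes d}$ with $e$ primitive. By Proposition~\ref{prop:char}, its character is $\sum_\nu d_{\nu,\kappa}\spc_\nu$ for a single partition $\kappa$.
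\end{rem}

\section{A family of indecomposable summands}\label{sec:summands}

From now on we assume that
\[
p>(2M+1)^2 .
\]
This implies $p>8mn+2$, since $8mn\le M^2$. In this section we find, in each class of $X/pX$, a weight which is the top weight of an indecomposable $V(\kappa)$.

\subsection{Top weights}

For a $p$-regular partition $\beta$, its Mullineux conjugate $\mull(\beta)$ is defined by $D^{\mull(\beta)}\cong D^\beta\otimes\sgn$. It is given by a combinatorial algorithm; see \cite{BK}.

\begin{lem}\label{lem:top}
Let $\beta$ be a $p$-regular partition with at most $r$ parts. Suppose that $\kappa=(\alpha_1,\dots,\alpha_n,\mull(\beta))$ is a $p$-regular partition with $\alpha_n\ge r$. Then $V(\kappa)$ has top weight $(\alpha_1,\dots,\alpha_n,\beta_1,\dots,\beta_r)$, with multiplicity one.
\end{lem}

\begin{proof}
We use \eqref{eq:hook}. If $[S^\nu:D^\kappa]\ne0$, then $(\nu_1,\dots,\nu_n)\le(\alpha_1,\dots,\alpha_n)$ lexicographically. Suppose that equality holds. James's row removal theorem \cite{J2} states that a decomposition number is unchanged when a common first row is deleted from both partitions. So
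\[
[S^\nu:D^\kappa]=[S^{\bar\nu}:D^{\mull(\beta)}]=[S^{\bar\nu'}:D^\beta].
\]
This vanishes unless $\beta$ dominates $\bar\nu'$, and it equals $1$ for the partition $\nu=(\alpha_1,\dots,\alpha_n,\beta')$.
\end{proof}

Let $\square=(m^n)$ be the rectangular partition with $n$ rows of length $m$. Let $\chi$ be the one-dimensional $\bG$-module on which $\bG_0$ acts by the $n$th power of the determinant on $V_\1$. It is trivial on $G$. Both $V(\square)$ and $E\otimes\chi\cong\Ind\chi$ have top weight $2\rho_\1$, with multiplicity one.

\begin{lem}\label{lem:rect}
We have $V(\square)^\tp\cong(E\otimes\chi)^\tp$.
\end{lem}

\begin{proof}
Choose $u_1,\dots,u_n\in V_\0$ of weights $\ep_1,\dots,\ep_n$, and a weight basis $w_1,\dots,w_m$ of $V_\1$. Regard $(\Sym^mV)^{\otimes n}\subset V^{\otimes mn}$ as a space of super polynomials in $n$ copies of $V$, indexed by a superscript $a$. The vector $w=\prod_{a,j}w_j^{(a)}$ spans a copy of $\chi|_{\bG_0}$. So it defines a map $f:\Ind\chi\to V^{\otimes mn}$.

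On polynomials in the $u_i^{(a)}$ and $w_j^{(a)}$, the positive odd root vectors act, up to nonzero scalars, by
\[
\sum_au_i^{(a)}\,\partial/\partial w_j^{(a)}\qquad(i\le n,\ j\le m).
\]
The product of these operators sends $w$ to $\pm\det(u_i^{(a)})^m\ne0$. Hence $f$ is nonzero in weight $2\rho_\1$. Both modules are self-dual, and $-2\rho_\1$ is $W$-conjugate to $2\rho_\1$. So the transpose $f^*:V^{\otimes mn}\to\Ind\chi$ is also nonzero in weight $2\rho_\1$.

The weight space $2\rho_\1$ of $V^{\otimes mn}$ lies in the $\mathfrak{gl}_n$-module $\langle u_1,\dots,u_n\rangle^{\otimes mn}$. As $p>mn$, this weight space is the direct sum of the space of highest weight vectors, which is the simple $\Sy_{mn}$-module $D^\square$, and the images of the lowering operators. Since $2\rho_\1$ is the top weight of $\Ind\chi$, the map $f$ sends that weight space into the first summand, and $f^*$ kills the second.

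Now $D^\square$ is simple and $e_\square D^\square\ne0$. So there are $\sigma,\tau\in\Sy_{mn}$ such that $f^*\tau e_\square\sigma f$ is nonzero in the top weight. This endomorphism of $\Ind\chi$ factors through $V(\square)$. By Fitting's lemma the two modules have a common summand containing the top weight.
\end{proof}

\subsection{The partition $\kappa(\La)$}

Let $\Xb$ be the set of $\La\in X$ such that, in each of the sequences
\[
(\La_1,\dots,\La_n,0)\qquad\text{and}\qquad(\La_{n+1},\dots,\La_{n+r},0),
\]
every term exceeds the next by more than $2Mp$ and by at most $(2M+1)p$. This is a set of representatives for $X/pX$. For $\La\in\Xb$ put $\beta=(\La_{n+1},\dots,\La_{n+r})$ and
\begin{equation}\label{eq:kappa}
\kappa(\La)=(\La_1,\dots,\La_n,\mull(\beta)).
\end{equation}

\begin{lem}\label{lem:mull}
We have $\mull(\beta)_1<Mp$. In particular, $\kappa(\La)$ and $\kappa(\La)-\square$ are $p$-regular partitions to which Lemma~\ref{lem:top} applies.
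\end{lem}

\begin{proof}
We have $\beta_j-\beta_{j+1}\le(2M+1)p\le(2M+2)(p-r)$. So $\beta$ is a componentwise sum of rectangles $(a^j)$ with $a\le p-r$, using at most $2M+2$ of them for each $j\le r$. These rectangles are $p$-cores, so their Specht modules are projective. Induce the outer tensor product of these Specht modules to $\Sy_{|\beta|}$.

By the Littlewood--Richardson rule, the ordinary character of this projective module contains $S^\beta$. All its constituents are dominated by $\beta$ and have at most $(M+1)r(r+1)$ rows. By triangularity, the projective cover of $D^\beta$ is a summand. Since $[S^{\mull(\beta)'}:D^\beta]=1$, the partition $\mull(\beta)'$ labels a constituent. Therefore $\mull(\beta)_1\le(M+1)r(r+1)<Mp$. Finally, $\La_n-m>Mp$.
\end{proof}

Let $T_0(\nu)$ be the indecomposable tilting $G_0$-module with highest weight $\nu$.

\begin{prop}\label{prop:ident}
Let $\La\in\Xb$. The $\bG$-module $V(\kappa(\La))$ is indecomposable, and has top weight $\La$ with multiplicity one. Let $P(\La)$ be the top summand of its restriction to $G$. Then
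\[
P(\La)\mid\Ind T_0(\La-2\rho_\1).
\]
\end{prop}

\begin{proof}
Write $\kappa=\kappa(\La)$ and $\kappa^-=\kappa-\square$. Comparing highest weights gives $T_N(\kappa)\mid T_N(\square)\otimes T_N(\kappa^-)$. By \eqref{eq:DDH}, a conjugate of $e_\kappa$ occurs in a decomposition of $e_\square\otimes e_{\kappa^-}$ into orthogonal idempotents. Hence $V(\kappa)\mid V(\square)\otimes V(\kappa^-)$.

By Lemma~\ref{lem:top}, both modules have top weight $\La$ with multiplicity one. Lemma~\ref{lem:rect} now gives
\[
V(\kappa)^\tp\cong\big(V(\square)\otimes V(\kappa^-)\big)^\tp\cong\big(E\otimes\chi\otimes V(\kappa^-)\big)^\tp .
\]
This module is relatively projective. By Corollary~\ref{cor:indec}, $V(\kappa)$ is indecomposable.

Restricting to $G$, we see that $P(\La)$ is the top summand of $\Ind(V(\kappa^-)|_{G_0})$. The $G_0$-module $V$ is tilting, and hence so is $V(\kappa^-)$. The top summand of $V(\kappa^-)|_{G_0}$ is therefore $T_0(\La-2\rho_\1)$. The module induced from it contains the weight $\La$, so it has $P(\La)$ as a summand.
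\end{proof}

\section{Restriction to the Frobenius kernel}\label{sec:frob}

In this section we show that $P(\La)$ restricts to a sum of shifts of one indecomposable projective $G_1T$-module. We then read off the baby Verma multiplicities of that module.

\subsection{Simple modules and baby Verma modules}

Let $\uu=\uu^-\uu^0\uu^+$ be the restricted enveloping algebra of $\g$. A \emph{$G_1T$-module} is a $\uu$-module with a compatible rational action of $T$. Let $\hat Z(\mu)=\uu\otimes_{\uu^0\uu^+}\kk_\mu$, and let $\hat L(\mu)$ be its simple quotient. The $\hat L(\mu)$, for $\mu\in X$, are all the simple $G_1T$-modules. The projective cover $\hat Q(\la)$ of $\hat L(\la)$ has a filtration by baby Verma modules, and
\begin{equation}\label{eq:recip}
(\hat Q(\la):\hat Z(\mu))=[\hat Z(\mu):\hat L(\la)].
\end{equation}
These are standard consequences of the triangular decomposition; see \cite{HN} and \cite[II.11.4]{Ja}. For $\gamma\in X$, tensoring with the character $\kk_{p\gamma}$ shifts all labels by $p\gamma$.

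We denote Frobenius twists by a superscript $(1)$, so that $(e^\mu)^{(1)}=e^{p\mu}$. Put
\[
D_\0=\prod_{\alpha\in\Phi_\0^+}(e^{\alpha/2}-e^{-\alpha/2}),\qquad D_\1=\prod_{\alpha\in\Phi_\1^+}(e^{\alpha/2}+e^{-\alpha/2}),\qquad D=D_\0/D_\1 .
\]
Then
\begin{equation}\label{eq:chZ}
D\cdot\ch\hat Z(\mu)=D_\0^{(1)}\,e^{\mu+\rho-p\rho_\0}.
\end{equation}

Let $\tilde G_0=Sp_{2n}\times Spin_m$ if $m\ge3$, and $\tilde G_0=G_0$ otherwise. Let $L_0(\xi)$ denote its simple modules. We need the following form of Steinberg's tensor product theorem (cf.\ \cite{SW}).

\begin{lem}\label{lem:steinberg}
A simple $G$-module $L$ is of the form $L_1\otimes L_0(\xi)^{(1)}$, where $L_1$ is a simple $\uu$-module with a compatible action of $\tilde G_0$.
\end{lem}

\begin{proof}
The connected group $G_0$ preserves each simple factor of $\uu/\rad\uu$. Hence it preserves each isotypic part of the $\uu$-socle of $L$. So $L$ is a sum of copies of one simple $\uu$-module $L_1$.

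The action of $G_0$ on the quotient $\End(L_1)$ of $\uu$ is a projective representation on $L_1$. It lifts to a representation of $\tilde G_0$. The differential of the lift differs from the given action of $\g_\0$ by a restricted character. This character is zero if $m\ne2$, as $\g_\0$ is perfect. If $m=2$, we remove it by twisting with a character of $SO_2$. Then $\Hom_\uu(L_1,L)$ is a simple $\tilde G_0$-module on which $\g_\0$ acts trivially. So it is of the form $L_0(\xi)^{(1)}$.
\end{proof}

\subsection{Projective modules}

Let
\[
C=\{A\in\mathbb R^{n+r}\mid A_1>\dots>A_n>0,\ \ A_{n+1}>\dots>A_{n+r}>0\}.
\]

\begin{prop}\label{prop:proj}
Let $\La\in\Xb$. There is an indecomposable projective $G_1T$-module $\hat P(\La)$ with top weight $\La$ whose multiplicities $c_\mu=(\hat P(\La):\hat Z(\mu))$ have the following properties.
\begin{enumerate}
\item[(a)] $D\cdot\ch P(\La)=\sum_{w\in W}\sgn(w)\sum_\mu c_\mu\,e^{w(\mu+\rho)}$.
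\item[(b)] If $c_\mu\ne0$, then $\mu+\rho\in C$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $P=P(\La)$. The pairing of $\La-2\rho_\1$ with each simple coroot of $G_0$ is at least $p-1$. So $T_0(\La-2\rho_\1)$ is a summand of a tensor product with the Steinberg module, and is projective over the restricted enveloping algebra of $\g_\0$. By Proposition~\ref{prop:ident}, $P$ is projective over $\uu$.

Let $\mathcal C$ be the category of $G$-modules whose weights all satisfy $\|\mu\|\le\|\La\|+M$. It contains $P$. For $R,R'\in\mathcal C$, the $G_0$-module $\Hom_\uu(R,R')$ is a Frobenius twist $R''^{(1)}$. Since $\|\La\|\le M(2M+1)p/2$, each weight $\gamma$ of $R''$ has $\|\gamma\|\le M(2M+1)+1$. Hence, for every even root $\alpha$,
\begin{equation}\label{eq:alcove}
\langle\gamma+\rho_\0,\alpha^\vee\rangle\le2\|\gamma\|+M\le4M^2+3M+2<p .
\end{equation}
So the dominant weights of $R''$ lie in the lowest alcove. By the linkage principle, $R''$ is semisimple.

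Now $\Hom_G(R,R')=\Hom_\uu(R,R')^{G_0}$, and taking invariants is exact on semisimple modules. Therefore a short exact sequence in $\mathcal C$ which splits over $\uu$ splits over $G$. We apply this twice. First, $P$ is projective in $\mathcal C$. Being indecomposable, it has a simple head. Second, $L=P/(\rad\uu)P$ is a semisimple $G$-module. Hence $L$ is simple.

Write $L=L_1\otimes L_0(\xi)^{(1)}$ as in Lemma~\ref{lem:steinberg}. Let $w_0$ be the longest element of $W$. Since $p(\xi-w_0\xi)$ is a weight of $\End_\uu(L)$, the bound \eqref{eq:alcove} shows that $\xi$ lies in the lowest alcove. So $\ch L_0(\xi)$ is given by Weyl's formula \cite[II.5.6]{Ja}.

Let $Q$ be the projective cover of $L_1$ among the $\uu$-modules graded by the weights of $\tilde G_0$. The module $P$ is projective over $\uu$ with head $L$. So $P\cong Q\otimes L_0(\xi)^{(1)}$ as graded $\uu$-modules. In particular $\ch Q$ is $W$-invariant. We define $\hat P(\La)=Q\otimes\kk_{p\xi}$. This is a summand of $P|_{G_1T}$ with top weight $\La$.

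By \eqref{eq:chZ},
\[
D\cdot\ch Q=D_\0^{(1)}\phi,\qquad\text{where}\quad\phi=e^{-p(\xi+\rho_\0)}\sum_\mu c_\mu e^{\mu+\rho}.
\]
Both $D$ and $D_\0^{(1)}$ are anti-invariant under $W$, so $\phi$ is invariant. Weyl's formula gives
\[
D\cdot\ch P=\phi\sum_{w\in W}\sgn(w)\,e^{pw(\xi+\rho_\0)}=\sum_{w\in W}\sgn(w)\,w\big(e^{p(\xi+\rho_\0)}\phi\big).
\]
This is (a).

For (b), write $\hat P(\La)=\hat Q(\la)$. If $c_\mu\ne0$, then $\mu-\la$ is a weight of $\uu^+$, by \eqref{eq:recip}. This applies to $\mu=\La$ as well. For each $i$, the sum of $|\alpha_i|$ over all positive roots is at most $M$. So the $i$th coordinates of the weights of $\uu^+$ lie in an interval of length $(p-1)M$. As $\|\rho\|\le M$, we get $\|\mu+\rho-\La\|\le Mp$. By the definition of $\Xb$, this forces $\mu+\rho\in C$.
\end{proof}

\begin{cor}\label{cor:proj}
\begin{enumerate}
\item[(a)] Every indecomposable projective $G_1T$-module is isomorphic to $\hat P(\La)\otimes\kk_{p\gamma}$ for a unique pair $(\La,\gamma)\in\Xb\times X$.
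\item[(b)] If $\mu+\rho\in C$, then $(\hat P(\La):\hat Z(\mu))$ is the coefficient of $e^{\mu+\rho}$ in the finite sum $D\cdot\ch V(\kappa(\La))$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) The group $pX$ acts freely on the indecomposable projectives, with $p^{n+r}$ orbits. The $p^{n+r}$ modules $\hat P(\La)$ lie in distinct orbits, since their top weights are distinct modulo $pX$.

(b) If $m$ is odd, then $\bG=G\times\{\pm1\}$. So the indecomposable module $V(\kappa(\La))$ restricts to $P(\La)$. If $m$ is even, then $G$ has index $2$ in $\bG$. So the restriction is $P(\La)$ or $P(\La)\oplus P(\La)^\sigma$, where the automorphism $\sigma$ changes the sign of $\ep_{n+r}$ and fixes $D$. No element of $\sigma W$, and no non-identity element of $W$, sends a point of $C$ into $C$. Now apply Proposition~\ref{prop:proj}.
\end{proof}

\section{The character formula}\label{sec:formula}

In this section we compute the coefficients in Corollary~\ref{cor:proj}(b) and obtain the irreducible characters.

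\subsection{A determinant}

Let $\mathbb T=\{t\in\frac m2+\Z\mid t\ge0\}$. Fix $\mu\in X$ with $A=\mu+\rho\in C$. Form the decreasing sequence which consists of $A_1,\dots,A_n$, followed by all $-t$ with $t\in\mathbb T\setminus\{A_{n+1},\dots,A_{n+r}\}$.

Let $I$ be a finite subset of $\mathbb T\setminus\{0,A_1,\dots,A_{n+r}\}$. Replace $-t$ by $t$ for each $t\in I$, and sort the result into a decreasing sequence $l_1>l_2>\cdots$. Let $\sgn_\mu(I)$ be the sign of the sorting permutation. There is a unique partition $\nu$ with
\begin{equation}\label{eq:l}
l_a=\nu_a+n+1-a-\tfrac m2\qquad(a\ge1),
\end{equation}
and we denote it by $\mu^I$. Then $(\mu^\emptyset)^\natural=\mu$ and $|\mu^I|=|\mu|+2\sum_{t\in I}t$.

We expand $1/D_\1$ as a series in the $e^{-\alpha}$, $\alpha\in\Phi_\1^+$. The next lemma is a super version of the modification rule for universal characters \cite{KT}.

\begin{lem}\label{lem:det}
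The coefficient of $e^{\mu+\rho}$ in $D\cdot\spc_\nu$ is $\sgn_\mu(I)$ if $\nu=\mu^I$, and is $0$ if $\nu$ is not of this form.
\end{lem}

\begin{proof}
Put $x_i=e^{\ep_i}$ and $y_j=e^{\ep_{n+j}}$, and write $\tilde z=z+z^{-1}$ for any variable $z$. Put $\theta_\pm(z)=z^{1/2}\pm z^{-1/2}$ if $m$ is odd, and $\theta_\pm=1$ if $m$ is even. Let $\Delta$ denote a Vandermonde product. Then
\[
H(z)=z^{m/2-n}\theta_+(z)\frac{\prod_j(\tilde z+\tilde y_j)}{\prod_i(\tilde z-\tilde x_i)},\qquad
D=\pm\frac{\Delta(\tilde x)\Delta(\tilde y)}{\prod_{i,j}(\tilde x_i+\tilde y_j)}\prod_i\frac{x_i-x_i^{-1}}{\theta_+(x_i)}\prod_j\theta_-(y_j).
\]
Take $k$ large compared with $\mu$ and $\nu$, and define $l_a$ from $\nu$ by \eqref{eq:l}. By \eqref{eq:sp}, up to a sign depending only on $k$, the element $\spc_\nu$ is the coefficient of $z_1^{l_1}\cdots z_k^{l_k}$ in
\[
\Delta(\tilde z)\prod_{a=1}^kz_a^{\,n-m/2}H(z_a).
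\]
Multiply by $D$, and use the Cauchy--Vandermonde identity
\[
\frac{\Delta(u)\Delta(\tilde x)}{\prod_{a,i}(u_a-\tilde x_i)}=\pm\det\Big(\frac1{u_a-\tilde x_1},\dots,\frac1{u_a-\tilde x_n},1,u_a,\dots,u_a^{k+r-n-1}\Big)_{1\le a\le k+r}
\]
for $u=(\tilde z_1,\dots,\tilde z_k,-\tilde y_1,\dots,-\tilde y_r)$. In the last $k+r-n$ columns we may use any monic polynomials of the same degrees. We use the polynomials $f_t$, for $t\in\mathbb T$ with $t<k+r-n$, defined by $\theta_+(z)f_t(\tilde z)=z^t+z^{-t}$ for $t>0$ and by $f_0=1$.

Distribute the remaining factors over the rows and columns, and extract the coefficient of $z_a^{l_a}$ in row $a$. Up to a sign independent of $\nu$, we find that $D\cdot\spc_\nu$ is the determinant with the following entries:
\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|cc}
&\text{column }i\le n&\text{column }t\\\hline
\text{row }a\le k&x_i^{l_a}-x_i^{-l_a}\text{ if }l_a>0,\text{ and }0\text{ otherwise}&\delta_{|l_a|,t}\\
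\text{row }j\le r&-\dfrac{\theta_-(y_j)(x_i-x_i^{-1})}{\theta_+(x_i)(\tilde x_i+\tilde y_j)}&\theta_-(y_j)f_t(-\tilde y_j)
\end{array}
\]
The lower left entry expands in non-positive powers of $x_i$. For $t>0$, the lower right entry is $\pm(y_j^t\pm y_j^{-t})$.

All $A_i$ are positive. So a term of the determinant contributes to $e^A$ exactly when three conditions hold. Each column $i$ is matched with a row having $l_a=A_i$. Each row $j$ is matched with the column $t=A_{n+j}$. Each remaining row $a$ is matched with the column $t=|l_a|$.

Such a term exists if and only if $\nu=\mu^I$ for some $I$, and it is then unique. Its contribution is $\sgn_\mu(I)$ times the contribution for $\nu=\mu^\emptyset$. The latter is $1$. Indeed, the top term of $D$ is $e^\rho$, and the top term of $\spc_{\mu^\emptyset}$ is that of $\mathrm{hs}_{\mu^\emptyset}$, namely $e^\mu$.
\end{proof}

\subsection{Decomposition numbers}

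For $\La\in\Xb$ and $\mu\in X$, we set
\begin{equation}\label{eq:c}
c_\mu(\La)=\begin{cases}\sum_I\sgn_\mu(I)\,d_{\mu^I,\kappa(\La)},&\text{if }\mu+\rho\in C;\\0,&\text{otherwise.}\end{cases}
\end{equation}
Only the finitely many $I$ with $|\mu^I|\le|\La|$ contribute. The numbers $d_{\nu,\kappa}$ are given by the $p$-Kazhdan--Lusztig polynomials \eqref{eq:RW}, for any $N$ satisfying \eqref{eq:N} with $d=|\La|$.

\begin{thm}\label{thm:main}
Let $p>(4n+2m+1)^2$.
\begin{enumerate}
\item[(a)] For all $\La\in\Xb$ and $\mu\in X$, we have $(\hat P(\La):\hat Z(\mu))=c_\mu(\La)$.
\item[(b)] Let $\La^\flat$ be the smallest $\mu$ with $c_\mu(\La)\ne0$. Every weight is of the form $\La^\flat+p\gamma$ for a unique pair $(\La,\gamma)\in\Xb\times X$, and for all $\mu\in X$,
\[
[\hat Z(\mu+p\gamma):\hat L(\La^\flat+p\gamma)]=c_\mu(\La).
\]
\end{enumerate}
\end{thm}

\begin{proof}
If $\mu+\rho\notin C$, then (a) is Proposition~\ref{prop:proj}(b). Otherwise it follows from Corollary~\ref{cor:proj}(b), Proposition~\ref{prop:char} and Lemma~\ref{lem:det}.

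By \eqref{eq:recip}, the smallest weight in a baby Verma filtration of $\hat Q(\la)$ is $\la$. Hence $\hat P(\La)\cong\hat Q(\La^\flat)$. Now (b) follows from (a), \eqref{eq:recip} and Corollary~\ref{cor:proj}(a).
\end{proof}

\begin{rem}
The terms with $I\ne\emptyset$ are needed. Let $n=m=1$, let $\La$ be divisible by $p$, and let $\mu=\La-1$. The term $I=\emptyset$ vanishes, because $|\mu^\emptyset|$ and $|\kappa(\La)|$ have different parities. The only other term is $I=\{1/2\}$, for which $\mu^I=(\La-1,1)$. Hence
\[
c_\mu(\La)=[S^{(\La-1,1)}:D^{(\La)}]=1 .
\]
This agrees with the fact that $\hat L(\La)$ is one-dimensional, so that $\hat L(\La-1)$ occurs in both $\hat Z(\La)$ and $\hat Z(\La-1)$.
\end{rem}

\subsection{Irreducible characters}

The matrix $([\hat Z(\mu):\hat L(\la)])_{\mu,\la}$ is given by Theorem~\ref{thm:main}. It is unitriangular for the partial order generated by the positive roots, whose intervals are finite. Let $(b_{\la,\mu})$ be its inverse.

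\begin{cor}\label{cor:irr}
Let $p>(4n+2m+1)^2$.
\begin{enumerate}
\item[(a)] For every $\la\in X$,
\[
\ch\hat L(\la)=\prod_{\alpha\in\Phi_\0^+}\frac{1-e^{-p\alpha}}{1-e^{-\alpha}}\prod_{\alpha\in\Phi_\1^+}(1+e^{-\alpha})\sum_\mu b_{\la,\mu}\,e^\mu .
\]
\item[(b)] Let $L$ be a simple $G$-module with top weight $\la$. Then
\[
\ch L=e^{-p\xi}\ch\hat L(\la)\cdot\ch L_0(\xi)^{(1)},
\]
where $\xi$ is any weight of $\tilde G_0$ such that $e^{-p\xi}\ch\hat L(\la)$ is $W$-invariant. Such a weight exists and is dominant.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) is obtained by inverting $\ch\hat Z(\mu)=\sum_\la[\hat Z(\mu):\hat L(\la)]\ch\hat L(\la)$.

For (b), write $L=L_1\otimes L_0(\xi)^{(1)}$ as in Lemma~\ref{lem:steinberg}. Comparing top weights gives $L_1\otimes\kk_{p\xi}\cong\hat L(\la)$. Since $\ch L_1$ is $W$-invariant, this $\xi$ has the required property and the formula holds for it. Any other choice differs from it by a $W$-fixed weight, which does not change the right-hand side.
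\end{proof}

The characters $\ch L_0(\xi)$ of the reductive group $\tilde G_0$ are given in terms of $p$-Kazhdan--Lusztig polynomials by \cite{RW,So}. Thus Corollary~\ref{cor:irr} expresses every irreducible character of $G$ through such polynomials.

\end{document}
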